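\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\title[Classification of KPP waves in the half-space]{Classification of KPP waves and entire solutions\\ in the half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
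  We classify the traveling waves of the KPP equation in the Dirichlet half-space, at every speed and in every dimension.
  The reaction need only satisfy $0<f(u)\le f'(0)u$ and a logarithmic regularity condition at $0$.
  The minimal-speed wave is unique up to translation, and the waves of each higher speed are in bijection with the nonzero finite measures on a portion of a sphere.

  These facts follow from a classification of all entire solutions.
  An explicit trace at time $-\infty$ identifies them, as an ordered topological space, with the finite measures on a closed half-ball.
  The same proof classifies entire solutions in the whole space, with no concavity assumption on $f$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the reaction--diffusion equation
\begin{equation}
  \label{eq:KPP}
  \begin{cases}
    \partial_t u = \frac12 \Delta u + f(u) & \text{in } \Omega,\\
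    u = 0 & \text{on } \partial\Omega.
  \end{cases}
\end{equation}
Our main interest is the half-space $\Omega=\HH^d\coloneqq\R^{d-1}\times\R_+$, but we also allow $\Omega=\R^d$.
The reaction is of KPP type:
\begin{equation}
  \label{eq:F1}
  f\in C^1([0,1]),\qquad f(0)=f(1)=0,\qquad 0<f(z)\le z\quad\text{for } z\in(0,1).
\end{equation}
We also assume that for some $M>0$ and $p>2$,
\begin{equation}
  \label{eq:F2}
  f(z)\ge z-Mz\,|\log z|^{-p}\quad\text{for } z\in(0,1).
\end{equation}
In particular $f'(0)=1$, which is only a choice of units.
Condition \eqref{eq:F2} holds for every KPP reaction with this normalization that is $C^{1,\gamma}$ near $0$.
Both hypotheses are in force throughout.
We do not assume that $f$ is concave, that $f(z)/z$ is monotone, or that $f'(1)<0$.

\subsection*{Motivation}

H.~Berestycki and Graham~\cite{BeG} showed that the half-space carries traveling waves exactly at the speeds $c\ge c_*\coloneqq\sqrt2$.
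J.~Berestycki, Graham, Kim, and Mallein~\cite{BGKM} then proved that for $f(u)=u-u^2$ the wave of speed $c_*$ is unique up to translation, while each higher speed has infinitely many waves.
Their proof uses branching Brownian motion, so it is limited to reactions that come from an offspring law.
They raised two questions.
Does uniqueness hold for general KPP reactions?
Can one classify all the waves?
We answer both.

The second question has a longer history in the whole space.
For concave $C^2$ reactions, Hamel and Nadirashvili~\cite{HN} built entire solutions by mixing planar waves according to a measure.
They showed that this construction captures every solution that vanishes in a backward cone of supercritical speed, and they conjectured that its closure contains all entire solutions.
Guo, Wang, and Zhou~\cite{GWZ} recently proved the conjecture, again for concave $C^2$ reactions on $\R^d$.
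They give the set of entire solutions an ordered linear structure, and they represent the critical part of a solution by a measure on a sphere.
Their argument starts from Li--Yau estimates that use concavity and fail near a Dirichlet boundary.
On the Dirichlet half-line, Lou, Lu, and Morita~\cite{LLM} constructed two types of entire solutions.
We know of no earlier classification in the presence of a boundary, or for general KPP reactions.

\subsection*{Results}

We write $x=(x',y)\in\R^{d-1}\times\R_+$ on $\HH^d$, and $e_1,\dots,e_d$ for the standard basis.
Let $\varphi\colon\R_+\to(0,1]$ be the unique solution of
\begin{equation}
  \label{eq:steady}
  \tfrac12\varphi''+f(\varphi)=0,\qquad \varphi(0)=0.
\end{equation}
Set $\bar u\coloneqq\varphi(y)$ if $\Omega=\HH^d$ and $\bar u\coloneqq1$ if $\Omega=\R^d$.

\begin{definition}
  Let $\m E$ be the set of classical solutions $u\colon\R\times\bar\Omega\to[0,1]$ of \eqref{eq:KPP} other than $\bar u$, with the topology of locally uniform convergence.
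  A \emph{traveling wave} of speed $c\ge0$ is a nonzero function $\Psi$ such that $\Psi(x-cte_1)$ belongs to $\m E$.
  When we discuss waves on $\HH^d$, we assume $d\ge2$.
\end{definition}

We begin with the minimal speed.

\begin{theorem}
  \label{thm:unique}
  Under \eqref{eq:F1} and \eqref{eq:F2}, the half-space $\HH^d$ has a traveling wave of speed $c_*$, and any two such waves are translates of each other.
  They depend only on $x_1$ and $y$.
\end{theorem}

This is a special case of a description of the whole of $\m E$.
Let
\begin{equation*}
  \m K\coloneqq\{\xi\in\bar\Omega:|\xi|\le\sqrt2\}\qquad\text{and}\qquad b(\xi)\coloneqq1-\tfrac12|\xi|^2 .
\end{equation*}
In the half-space we write $\xi=(\lambda,\mu)$ with $\mu\ge0$.
Let $\m M$ be the set of finite nonnegative measures on $\m K$, with the weak topology.
Given $u\in\m E$ and $s>0$, we define $\nu_s\in\m M$ by
\begin{equation}
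  \label{eq:nus}
  \nu_s(\mathrm d\xi)\coloneqq\Big(\frac s{2\pi}\Big)^{d/2}\,b(\xi)\,\e^{sb(\xi)}\dd\xi\times
  \begin{cases}
    2\mu\,u(-s,-s\lambda,s\mu)&\text{if }\Omega=\HH^d,\\
    u(-s,-s\xi)&\text{if }\Omega=\R^d.
  \end{cases}
\end{equation}

\begin{theorem}
  \label{thm:entire}
  Let $d\ge1$ and $\Omega\in\{\HH^d,\R^d\}$.
  For every $u\in\m E$, the measures $\nu_s$ converge as $s\to\infty$ to a measure $\tr u\in\m M$, called the \emph{trace} of $u$.
  Moreover:
  \begin{enumerate}[label=\textup{(\roman*)}]
  \item The map $\tr\colon\m E\to\m M$ is a homeomorphism.
  \item We have $u_1\le u_2$ if and only if $\tr u_1\le\tr u_2$.
  \item If $t_0\in\R$ and $\Omega+x_0=\Omega$, then $u(\cdot+t_0,\cdot+x_0)$ has trace $\e^{(1+|\xi|^2/2)t_0-\xi\cdot x_0}\tr u$.
  \end{enumerate}
\end{theorem}

We write $u_\nu$ for the solution with trace $\nu$.
Part (iii) singles out the waves.
Define
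\begin{equation*}
  \m P_c\coloneqq\{\xi\in\m K:|\xi-ce_1|^2=c^2-2\}.
\end{equation*}
This set is empty for $0\le c<c_*$ and is the single point $\sqrt2e_1$ for $c=c_*$.
For $c>c_*$ it is a closed piece of a $(d-1)$-dimensional sphere.

\begin{theorem}
  \label{thm:waves}
  The map $\nu\mapsto u_\nu(0,\cdot)$ is a bijection from the nonzero finite measures on $\m P_c$ to the traveling waves of speed $c$.
  Every wave is strictly decreasing in $x_1$ and converges to $\bar u$ and $0$ as $x_1\to-\infty$ and $x_1\to+\infty$, respectively.
\end{theorem}

The trace also determines where the front lies and how the solution decays ahead of it.
Each $\xi\in\m K$ indexes a positive solution of the linearized equation:
\begin{equation*}
  E_\xi(t,x)\coloneqq\e^{(1+|\xi|^2/2)t-\lambda\cdot x'}\,\frac{\sinh\mu y}{\mu}\ \text{ on }\HH^d,
  \qquad
  E_\xi(t,x)\coloneqq\e^{(1+|\xi|^2/2)t-\xi\cdot x}\ \text{ on }\R^d .
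\end{equation*}
Here and below, quotients are extended by continuity where the denominator vanishes.
For $\nu\neq0$ and $x\in\Omega$, let $T_\nu(x)$ be the unique time $t$ at which $\int E_\xi(t,x)\,\nu(\mathrm d\xi)=\bar u(x)$.

\begin{theorem}
  \label{thm:tail}
  There are $\delta,C,L_0>0$ and $(C_\theta)_{\theta\in(0,1)}$, depending only on $f$ and $d$, such that the following hold for all $\nu\in\m M\setminus\{0\}$ and $(t,x)\in\R\times\Omega$.
  Let $L\coloneqq T_\nu(x)-t$.
  \begin{enumerate}[label=\textup{(\roman*)}]
  \item If $u_\nu(t,x)=\theta\bar u(x)$, then $|L|\le C_\theta$.
  \item If $L\ge L_0$, then for some $r$ with $|r|\le CL^{-\delta}$,
    \begin{equation*}
      u_\nu(t,x)=(1+r)\int_{\m K}\frac{1-\e^{-2Lb(\xi)}}{b(\xi)}\,E_\xi(t,x)\,\nu(\mathrm d\xi).
    \end{equation*}
  \end{enumerate}
\end{theorem}

As a consequence, the logarithmic shift found in~\cite{BGKM} occurs for all of our reactions.

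\begin{corollary}
  \label{cor:log}
  Let $\Phi(x_1,y)$ be the wave on $\HH^d$ whose trace is the unit mass at $\sqrt2e_1$.
  Let $w_*$ be the wave of speed $c_*$ on $\R$ with $w_*(x_1)\sim\sqrt2x_1\e^{-\sqrt2x_1}$ as $x_1\to\infty$.
  Then $\Phi\big(x_1+\frac1{\sqrt2}\log y,y\big)\to w_*(x_1)$ uniformly in $x_1$ as $y\to\infty$.
\end{corollary}

The proof of Theorem~\ref{thm:entire} is analytic and has three steps.
First, division by $y$ turns the Dirichlet problem in $\HH^d$ into an equation on all of $\R^{d+2}$.
This classical device is the counterpart of the Bessel spine in~\cite{BGKM}.
Second, the Appell transform~\cite{Appell,Widder} sends time $-\infty$ to time $0$ and sends the backward cone of speed $c_*$ to a fixed ball.
The nonlinearity then acts almost like a Dirichlet condition on the boundary of this ball, and $\tr u$ is an initial trace in the spirit of~\cite{MV}.
The principle that KPP absorption behaves like a Dirichlet condition is familiar from the Cauchy problem~\cite{Gartner,HNRR}.
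Third, we prove a tail estimate that is uniform over all solutions and all points.
With it, the sliding method~\cite{BN} can take the place of concavity.

\begin{remark}
  When $\Omega=\R^d$ and $f$ is concave and $C^2$, Theorem~\ref{thm:entire} overlaps substantially with~\cite{GWZ}, which also contains a form of Theorem~\ref{thm:tail}(i) for measures on the sphere $|\xi|=\sqrt2$.
  Our result extends the closure theorem of~\cite{GWZ} to nonconcave reactions.
  Indeed, by (iii), a point mass at $\xi$ gives a planar wave if $\xi\ne0$ and a function of $t$ alone if $\xi=0$.
  By (ii), a finite sum of masses at distinct points gives the least entire solution above the corresponding planar solutions.
  By (i), these solutions are dense in $\m E$.
\end{remark}

\begin{remark}
  The exponent in \eqref{eq:F2} cannot be lowered in Theorem~\ref{thm:entire}.
  Bouin and Henderson~\cite{BH} study reactions that satisfy \eqref{eq:F1} and \eqref{eq:F2} with $p=2$.
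  In our normalization, they show that the minimal-speed wave on $\R$ is asymptotic to a multiple of $x^\alpha\e^{-\sqrt2x}$ with $\alpha>1$.
  The mass of $\nu_s$ then grows like $s^{(\alpha-1)/2}$, so the trace does not exist.
  We do not know whether Theorem~\ref{thm:unique} survives without \eqref{eq:F2}.
\end{remark}

\subsection*{Organization}

Section~\ref{sec:apriori} removes the boundary and bounds entire solutions in a backward cone.
We define the trace in Section~\ref{sec:trace} and show in Section~\ref{sec:construction} that every measure is a trace.
Section~\ref{sec:tail} contains the tail estimate.
In Section~\ref{sec:uniqueness} we show that the trace determines the solution and prove the results stated above.

We write $A\lesssim B$ if $A\le CB$ for a constant $C$ that depends only on $f$, $d$, and any parameters shown as subscripts.
We set $\br x\coloneqq1+|x|$, and $G_t$ denotes the centered Gaussian density with covariance $t\,\mathrm{Id}$.
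Decreasing $p$ and increasing $M$ if necessary, we assume $p\le5$.
We then fix
\begin{equation}
  \label{eq:delta}
  \delta\coloneqq\frac{p-2}{2(p+1)}\in\big(0,\tfrac14\big],\qquad\text{so that}\qquad p\big(\tfrac12-\delta\big)=1+\delta .
\end{equation}

\section{Entire solutions in a backward cone}
\label{sec:apriori}

In this section we show that in the past, an entire solution exceeds the bound suggested by the linearized equation by at most a polynomial factor.
The estimate is uniform in the distance to the boundary.

\subsection{Removing the boundary}

A solution of \eqref{eq:steady} with values in $(0,1]$ is concave, so it increases to a zero of $f$, which must be $1$.
It follows that $\varphi'=2(\int_\varphi^1f)^{1/2}$.
This identity both determines and constructs $\varphi$.
We see that $\varphi<1$, $\varphi'>0$, $\varphi''<0$, and $\varphi$ is comparable to $\min\{y,1\}$.
The solution of \eqref{eq:KPP} in $\HH^d$ with initial value $1$ decreases to a positive solution of \eqref{eq:steady}, hence to $\varphi$.
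By comparison, every $u\in\m E$ satisfies $u\le\bar u$.

If $\Omega=\R^d$, let $D\coloneqq d$ and $\rho\coloneqq1$.
If $\Omega=\HH^d$, let $D\coloneqq d+2$, write points of $\R^D$ as $(x',\mathbf y)\in\R^{d-1}\times\R^3$, and let $\rho\coloneqq|\mathbf y|$.
We view functions on $\HH^d$ as functions on $\R^D$ through $y=|\mathbf y|$, and we identify $(x',y)\in\HH^d$ with $(x',y,0,0)\in\R^D$.
Given $u\in\m E$, define
\begin{equation*}
  v\coloneqq\frac u\rho,\qquad\bar v\coloneqq\frac{\bar u}\rho,\qquad\hat u\coloneqq\frac u{\bar u}=\frac v{\bar v},\qquad V\coloneqq1-\frac{f(u)}u\in[0,1].
\end{equation*}
Division by $y$ conjugates the Dirichlet heat semigroup on $\R_+$ to the heat semigroup on radial functions in $\R^3$.
By Duhamel's formula, $v$ is therefore a bounded mild solution of
\begin{equation}
  \label{eq:v}
  \partial_tv=\tfrac12\Delta v+(1-V)v\quad\text{in }\R\times\R^D .
\end{equation}
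In particular, it is continuous and is a strong solution.
In the same way, $\bar v-v$ and the difference of two such functions $v$ solve equations $\partial_tw=\frac12\Delta w+qw$ in $\R\times\R^D$ with $|q|\le\Lambda\coloneqq\max|f'|$.
Nonnegative solutions of such equations obey the parabolic Harnack inequality~\cite{Lieberman}:
\begin{equation}
  \label{eq:Harnack}
  w(t+\tau,x)\gtrsim_{\tau,R}w(t,z)\qquad\text{if }\tau>0\text{ and }|x-z|\le R .
\end{equation}
Applying this to $\bar v-v$ and using forward uniqueness, we see that $\hat u<1$ everywhere.

Given a \emph{base point} $P=(t_0,x_0)\in\R\times\Omega$, we define
\begin{equation*}
  v^P(t,x)\coloneqq\frac{v(t_0+t,x_0+x)}{\bar v(x_0)},\qquad\text{so that}\qquad v^P(t,0)=\hat u(t_0+t,x_0).
\end{equation*}
This function solves \eqref{eq:v} with a translated potential, which we still call $V$.
In the half-space, $\bar v$ is comparable to $\br{\mathbf y}^{-1}$.
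So in both geometries there is a constant $C_0$ with $\bar v(x)\le C_0\br{x-z}\bar v(z)$ for all $x,z\in\R^D$.
Hence
\begin{equation}
  \label{eq:crude}
  v^P(t,x)\le C_0\br x\qquad\text{and}\qquad u(t_0+t,x_0+x)\le\hat u(t_0+t,x_0+x)\le C_0\br x\,v^P(t,x).
\end{equation}
Then \eqref{eq:F2} shows that for $a>0$,
\begin{equation}
  \label{eq:Vsmall}
  V(t,x)\le Ma^{-p}\qquad\text{wherever}\qquad C_0\br x\,v^P(t,x)\le\e^{-a}.
\end{equation}
From now on, the boundary enters our estimates for $v^P$ mainly through the factors $\br x$ above, which do not depend on $P$.

\begin{proposition}
  \label{prop:cone}
  There is a constant $K$ such that if $u\in\m E$ and $\hat u(P)\le1-\eta$ with $\eta\in(0,1)$, then
  \begin{equation*}
    v^P(-s,x)\lesssim_\eta s^K\,\e^{-s+|x|^2/(2s)}\qquad\text{for }s\ge1\text{ and }|x|\le\sqrt2s .
  \end{equation*}
\end{proposition}

\subsection{Decay in the past}

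We first treat $x=0$, with a rough rate.

\begin{lemma}
  \label{lem:past}
  If $\hat u(t_0,x_0)\le1-\eta$, then $\hat u(t_0-s,x_0)\lesssim_\eta\e^{-s/2}$ for all $s\ge0$.
\end{lemma}

\begin{proof}
  Choose $R$ so that the principal Dirichlet eigenvalue of $-\frac12\Delta$ on a ball of radius $R$ in $\R^d$ is $\frac14$.
  Let $\psi$ be the positive eigenfunction on $B_R((R+1)e_d)$, with maximum $1$ and extended by $0$.
  Fix $\eps_0\in(0,1)$ such that $f(z)\ge\frac34z$ on $[0,\eps_0]$.
  Then $\eps\e^{t/2}\psi$ is a subsolution of \eqref{eq:KPP} as long as $\eps\e^{t/2}\le\eps_0$.
  Also, for $\eps\in(0,\eps_0]$, the function $\eps\psi$ is a stationary subsolution that is strict where it is positive.

  Let $w$ solve \eqref{eq:KPP} in $\HH^d$ with initial value $\eps_0\psi$.
  Raising $\eps$ from $0$ to $\eps_0$, we see that every positive steady state lies above $\eps_0\psi$.
  So $w$ increases to the least positive steady state.
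  The latter is invariant under horizontal translations and thus equals $\varphi$.
  The convergence holds locally in $C^1$ up to the boundary.
  Hence we can choose $Y$ with $\varphi(Y)>1-\eta/2$, and then $T$ with
  \begin{equation*}
    w(t,0,y)>(1-\eta/2)\,\varphi(y)\qquad\text{for }t\ge T\text{ and }0<y\le Y .
  \end{equation*}

  If $\Omega=\HH^d$ and $x_0$ has height $y_0$, let $h\coloneqq x_0-\min\{y_0,Y\}e_d$.
  If $\Omega=\R^d$, let $h\coloneqq x_0-Ye_d$.
  Then $h+\HH^d\subset\Omega$, and $w(t,x_0-h)>(1-\eta)\bar u(x_0)$ for $t\ge T$.
  Suppose $\eps\coloneqq\hat u(t_0-s,x_0)$ is positive.
  The support of $\psi(\cdot-h)$ lies within distance $2R+1+Y$ of $x_0$, and $\bar u\ge\varphi(1)$ on it.
  So \eqref{eq:Harnack} gives $u(t_0-s+1,\cdot)\gtrsim_\eta\eps\psi(\cdot-h)$.
  By comparison, $u\ge\eps_0\psi(\cdot-h)$ at a time $t_1\le t_0-s+2\log(1/\eps)+C_\eta$.
  Therefore $u(t,x_0)\ge w(t-t_1,x_0-h)>(1-\eta)\bar u(x_0)$ for all $t\ge t_1+T$.
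  This forces $t_0<t_1+T$, and hence $s<2\log(1/\eps)+C_\eta+T$.
\end{proof}

\subsection{A subsolution}

To reach the rest of the cone, we transport information to the axis $x=0$.
As in~\cite{BGKM}, we derive an upper bound from a moving subsolution of compact support.
Here the support widens and then narrows at the diffusive rate, which keeps the loss polynomial.

\begin{lemma}
  \label{lem:sub}
  There is a constant $K_1$ such that for all $u\in\m E$, base points $P$, $t\in\R$, $S\ge1$, and $|z|\le\sqrt2S$,
  \begin{equation*}
    v^P(t,0)\gtrsim(1+S)^{-K_1}\min\big\{1,\ \e^{S-|z|^2/(2S)}\,v^P(t-S-2,z)\big\}.
  \end{equation*}
\end{lemma}

\begin{proof}
  Write $z=-\lambda S\omega$ with $|\omega|=1$ and $\lambda\in[0,\sqrt2]$, and let $\beta\coloneqq1-\lambda^2/2\ge0$.
  For $\sigma\in[0,S]$, set
  \begin{equation*}
    \tilde v(\sigma,x)\coloneqq v^P(t-S-1+\sigma,x),\qquad\zeta\coloneqq x-z-\lambda\sigma\omega,\qquad r(\sigma)\coloneqq\sqrt{1+\sigma(S-\sigma)/S}.
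  \end{equation*}
  Then $r\ge1$, $|rr'|\le\frac12$, and $\int_0^Sr^{-2}\le4\log(1+S)$.
  Let $\psi\coloneqq q_+^2$, where $q(\zeta)\coloneqq1-|\zeta-2\omega|^2$.
  On $\{q>0\}$ we have $|\nabla\psi|\le4q$ and $\Delta\psi=8(1-q)-4Dq$, so
  \begin{equation*}
    \tfrac32|\nabla\psi|-\tfrac12\Delta\psi\le(10+2D)q-4\le a_0\psi\qquad\text{for }a_0\coloneqq(10+2D)^2/16 .
  \end{equation*}
  Let $a\coloneqq a_0+2^pM$ and define
  \begin{equation*}
    w(\sigma,x)\coloneqq\eps\exp\Big(-\beta(S-\sigma)-\lambda\omega\cdot\zeta-a\int_0^\sigma r^{-2}\Big)\,\psi\Big(\frac\zeta{r(\sigma)}\Big).
  \end{equation*}
  On the support of $w$ we have $r\le\omega\cdot\zeta\le|\zeta|\le3r$.
  A direct computation with the bounds above gives
  \begin{equation*}
    \partial_\sigma w-\tfrac12\Delta w-w\le-2^pMr^{-2}w .
  \end{equation*}

  We take $\eps\coloneqq\kappa\min\{(1+S)^{-1},\,\e^{\beta S}v^P(t-S-2,z)\}$ for a small constant $\kappa$.
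  By \eqref{eq:Harnack}, we then have $w\le\tilde v$ at $\sigma=0$.
  Next, $\beta(S-\sigma)+\lambda r\ge(r-1)/2$.
  This is clear if $\lambda\ge1$, and otherwise it follows from $\beta\ge\frac12$ and $r\le1+S-\sigma$.
  Since $\br x\lesssim1+S$ on the support of $w$, we obtain $C_0\br xw\le\e^{-r/2}$ if $\kappa$ is small.
  By \eqref{eq:Vsmall}, $V\le2^pMr^{-2}$ wherever $\tilde v<w$.
  On that set, $w-\tilde v$ is thus a subsolution of $\partial_\sigma-\frac12\Delta-1$.
  The maximum principle yields $w\le\tilde v$ on $[0,S]\times\R^D$.

  At $\sigma=S$ we have $\zeta=x$ and $r=1$, so $v^P(t-1,2\omega)\ge w(S,2\omega)\gtrsim\eps(1+S)^{-4a}$.
  Since $\beta S=S-|z|^2/(2S)$, the lemma follows from one more application of \eqref{eq:Harnack}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
  By \eqref{eq:crude}, we may assume that $s$ is large in terms of $\eta$.
  Let $\tau\coloneqq2(K_1+1)\log s$ and $S\coloneqq s-\tau-2\ge s/2$.
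  Lemma~\ref{lem:past} gives $v^P(-\tau,0)\lesssim_\eta s^{-K_1-1}$.
  So when we apply Lemma~\ref{lem:sub} at $t=-\tau$, the minimum is less than $1$.
  That is, $v^P(-s,x)\le\e^{-S+|x|^2/(2S)}$ for $|x|\le\sqrt2S$.
  For $\sqrt2S\le|x|\le\sqrt2s$, the exponential is at least $1$, and \eqref{eq:crude} gives the same bound with an extra factor $Cs$.
  Finally, for $|x|\le\sqrt2s$,
  \begin{equation*}
    -S+\frac{|x|^2}{2S}\le-s+\frac{|x|^2}{2s}+3(s-S),
  \end{equation*}
  and $s-S=2(K_1+1)\log s+2$.
\end{proof}

\section{The trace}
\label{sec:trace}

We now prove that the measures \eqref{eq:nus} converge.
Extend $b(\xi)=1-\frac12|\xi|^2$ to $\R^D$ and let $\m B\coloneqq\{b\ge0\}$.
Given a base point $P$, we define the Appell transform of $v^P$ and three related quantities:
\begin{gather*}
  m_s(\xi)\coloneqq\Big(\frac s{2\pi}\Big)^{D/2}\e^{sb(\xi)}\,v^P(-s,-s\xi),\qquad\nu^P_s\coloneqq b_+m_s\dd\xi,\\
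  I(s)\coloneqq\int b_+m_s,\qquad J(s)\coloneqq\int m_s=\e^s\,\big(G_s*v^P(-s,\cdot)\big)(0).
\end{gather*}
We write $|\nu|$ for the total mass of a measure $\nu$.

\begin{proposition}
  \label{prop:trace}
  Let $u\in\m E$ and $\hat u(P)\le1-\eta$.
  Then $\nu_s^P$ converges weakly to a measure $\nu^P$ on $\m B$.
  For every polynomial $\chi$ and all $s\ge1$,
  \begin{equation}
    \label{eq:rate}
    \Big|\int\chi\dd\nu^P_s-\int\chi\dd\nu^P\Big|\lesssim_{\eta,\chi}s^{-\delta}\qquad\text{and}\qquad J(s)\lesssim_\eta\sqrt s .
  \end{equation}
  Moreover, $|\nu^P|\lesssim_\eta1$ and $\hat u(P)\lesssim_\eta|\nu^P|^{1/2}$.
\end{proposition}

Until the end of its proof, implicit constants may depend on $\eta$.

\subsection{Strategy}

Equation \eqref{eq:v} becomes
\begin{equation}
  \label{eq:m}
  \partial_sm_s=-\frac1{2s^2}\Delta m_s+Vm_s,
\end{equation}
where $V$ is evaluated at $(-s,-s\xi)$.
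In the variable $1/s$, this is the forward heat equation with absorption.
In particular,
\begin{equation}
  \label{eq:Jprime}
  J'(s)=\int Vm_s\ge0,\qquad m_s\le G_{1/(2s)}*m_{2s},\qquad\hat u(P)\le J(s).
\end{equation}
The absorption is weak inside $\m B$, and $m_s$ is negligible outside $\m B$.
The two regimes meet in a layer much thinner than the diffusive length $s^{-1/2}$.
Because the weight $b$ is small in this layer, $I$ varies slowly in terms of $J$.
Conversely, diffusion prevents $m_s$ from concentrating near $\partial\m B$, so $I$ controls $J$.
Each pass through these two estimates gains a power of $s$.

Let $\ell_s\coloneqq s^{-1/2-\delta}$.
We call $\{b>\ell_s\}$ the \emph{inner zone}, $\{|b|\le\ell_s\}$ the \emph{layer}, and $\{b<-\ell_s\}$ the \emph{outer zone}.
For $s\ge1$, \eqref{eq:crude} gives
\begin{equation}
  \label{eq:outer}
  m_s(\xi)\lesssim s^{D/2+1}\br\xi\,\e^{sb(\xi)} .
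\end{equation}
So the integral of $m_s$ against any fixed polynomial over the outer zone is $O(s^{-3})$.
Combining \eqref{eq:outer} with Proposition~\ref{prop:cone} and increasing $K$, we get
\begin{equation}
  \label{eq:Jpoly}
  I(s)\le J(s)\lesssim s^K .
\end{equation}
In the inner zone, Proposition~\ref{prop:cone} gives $C_0\br{s\xi}v^P(-s,-s\xi)\le\exp(-\frac12s^{1/2-\delta})$ for large $s$.
By \eqref{eq:Vsmall} and \eqref{eq:delta},
\begin{equation}
  \label{eq:inner}
  V\lesssim s^{-1-\delta}\quad\text{in the inner zone, for all }s\ge1 .
\end{equation}

\subsection{Convergence}

\begin{lemma}
  \label{lem:boot}
  Let $A\ge0$ and $a\in[-1,K]$, and suppose $I(s)\lesssim A+s^a$ for all $s\ge1$.
  Then for $1\le s\le s'\le2s$ and every polynomial $\chi$,
  \begin{equation*}
    J(s)\lesssim\sqrt s\,(A+s^a)\qquad\text{and}\qquad\Big|\int\chi\dd\nu^P_{s'}-\int\chi\dd\nu^P_s\Big|\lesssim_\chi s^{-\delta}(A+s^a).
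  \end{equation*}
  The implicit constants do not depend on $A$.
\end{lemma}

\begin{proof}
  Let $\eps\in(0,\frac12]$.
  The set $\{|b|\le\eps s^{-1/2}\}$ lies in a spherical shell of width $2\sqrt2\eps s^{-1/2}$, so it meets any ball of radius $r$ in volume $O(\eps s^{-1/2}r^{D-1})$.
  Every translate of $G_{1/(2s)}$ therefore has mass at most $C\eps$ on it.
  By \eqref{eq:Jprime}, the mass of $m_s$ on this set is at most $C\eps J(2s)$.
  We use the definition of $I$ where $b>\eps s^{-1/2}$ and \eqref{eq:outer} where $b<-\eps s^{-1/2}$.
  This gives
  \begin{equation*}
    J(s)\le C\eps J(2s)+\eps^{-1}\sqrt s\,I(s)+C_\eps s^{-3}.
  \end{equation*}
  Fix $\eps$ with $C\eps\le2^{-K-1}$ and iterate.
  By \eqref{eq:Jpoly}, the remainder $2^{-(K+1)j}J(2^js)$ tends to $0$.
  Thus
  \begin{equation*}
    J(s)\lesssim s^{-3}+\sum_{j\ge0}2^{-(K+1)j}(2^js)^{1/2}I(2^js)\lesssim\sqrt s\,(A+s^a).
  \end{equation*}

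  Now let $F(s)\coloneqq\int\chi b\,m_s$.
  It differs from $\int\chi\dd\nu_s^P$ by $O_\chi(\ell_sJ(s)+s^{-3})$.
  By \eqref{eq:m},
  \begin{equation*}
    F'(s)=-\frac1{2s^2}\int\Delta(\chi b)\,m_s+\int\chi b\,Vm_s .
  \end{equation*}
  In the last integral, we use \eqref{eq:inner} in the inner zone, $|b|\le\ell_s$ and \eqref{eq:Jprime} in the layer, and \eqref{eq:outer} in the outer zone.
  We find
  \begin{equation*}
    |F'(s)|\lesssim_\chi s^{-2}J(s)+s^{-1-\delta}I(s)+\ell_sJ'(s)+s^{-3}.
  \end{equation*}
  Since $J$ is nondecreasing and $s^{-1}\le\ell_s$, it follows that
  \begin{equation*}
    \int_s^{2s}|F'|\lesssim_\chi\ell_sJ(2s)+s^{-\delta}\sup_{[s,2s]}I+s^{-2}\lesssim s^{-\delta}(A+s^a).\qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
  Suppose $I(s)\lesssim s^a$ for some $a\in[0,K]$.
  Apply Lemma~\ref{lem:boot} with $A=0$ and $\chi=1$, and sum over the dyadic scales between $1$ and $s$.
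  This gives the same bound with $a$ replaced by $\max\{a-\delta/2,0\}$.
  Starting from \eqref{eq:Jpoly}, we reach $I\lesssim1$ in finitely many steps.
  Lemma~\ref{lem:boot} then shows that $J\lesssim\sqrt s$ and that $\int\chi\dd\nu_s^P$ converges at rate $s^{-\delta}$.
  The masses are bounded and polynomials are dense in $C(\m B)$, so $\nu_s^P$ has a weak limit $\nu^P$ with $N\coloneqq|\nu^P|\lesssim1$.

  Next, suppose $I(s)\lesssim N+s^a$ for some $a\in[-1,0]$.
  We know this for $a=0$.
  Apply Lemma~\ref{lem:boot} with $A=N$ and sum over the dyadic scales between $s$ and $\infty$.
  We obtain $|I(s)-N|\lesssim N+s^{a-\delta}$.
  In finitely many steps we reach $a=-1$.
  Then \eqref{eq:Jprime} and Lemma~\ref{lem:boot} give
  \begin{equation*}
    \hat u(P)\le J(s)\lesssim N\sqrt s+s^{-1/2}\quad\text{for all }s\ge1 .
  \end{equation*}
  We take $s=1+1/N$, or let $s\to\infty$ if $N=0$.
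\end{proof}

\subsection{Translations and the location of the front}

We next change the base point.
Let $k_s\coloneqq\e^sG_s$, so that
\begin{equation*}
  \int\chi\dd\nu_s^P=\int(\chi b_+)(-x/s)\,k_s(x)\,v^P(-s,x)\dd x .
\end{equation*}
Replace $v^P$ here by a translate $v^P(\cdot+t_1,\cdot+x_1)$, where $(t_1,x_1)\in\R\times\R^D$ is fixed.
Put $s'\coloneqq s-t_1$, $z\coloneqq x+x_1$, and $\xi\coloneqq-z/s'$.
Uniformly for $|\xi|\le2$,
\begin{equation*}
  -\frac xs=\xi+O(s^{-1})\qquad\text{and}\qquad\frac{k_s(x)}{k_{s'}(z)}=\e^{(1+|\xi|^2/2)t_1-\xi\cdot x_1}+O(s^{-1}).
\end{equation*}
Because $\chi b_+$ is Lipschitz, the total error is $O(J(s')/s)$, which tends to $0$ by \eqref{eq:rate}.
So the measures associated with the translate converge to $\e^{(1+|\xi|^2/2)t_1-\xi\cdot x_1}\nu^P$.

In particular, the measures associated with $v$ itself converge to a limit $\nu$, and for every base point $P=(t_0,x_0)$,
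\begin{equation}
  \label{eq:shift}
  \nu^P=\bar v(x_0)^{-1}\,\e^{(1+|\xi|^2/2)t_0-\xi\cdot x_0}\,\nu .
\end{equation}
When $\Omega=\HH^d$, the measures associated with $v$ are invariant under rotations of the last three coordinates.
We identify such measures on $\m B$ with measures on $\m K$ through $(\lambda,\boldsymbol\mu)\mapsto(\lambda,|\boldsymbol\mu|)$.
In polar coordinates, they become exactly the measures \eqref{eq:nus}.
This proves that $\tr u=\nu$ exists and that Theorem~\ref{thm:entire}(iii) holds.

The spherical average of $\e^{-\boldsymbol\mu\cdot\mathbf y}$ is $\sinh(\mu y)/(\mu y)$.
So in both geometries,
\begin{equation}
  \label{eq:N}
  N(P)\coloneqq|\nu^P|=\frac1{\bar u(x_0)}\int_{\m K}E_\xi(t_0,x_0)\,\nu(\mathrm d\xi).
\end{equation}
Since $1\le1+|\xi|^2/2\le2$ on $\m K$,
\begin{equation}
  \label{eq:Ngrowth}
  \e^\tau N(t,x)\le N(t+\tau,x)\le\e^{2\tau}N(t,x)\qquad\text{for }\tau\ge0 .
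\end{equation}
The explicit function $N$ locates the front.

\begin{lemma}
  \label{lem:front}
  The following hold for all $u\in\m E$ and $P\in\R\times\Omega$.
  \begin{enumerate}[label=\textup{(\roman*)}]
  \item If $\hat u(P)\le1-\eta$, then $N(P)\lesssim_\eta1$.
  \item We have $\hat u(P)\lesssim N(P)^{1/2}$. In particular, $u=0$ if $\tr u=0$.
  \item If $N(P)\le A$, then $\hat u(P)\le1-\eta_A$, where $\eta_A>0$ depends only on $A$, $f$, and $d$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Proposition~\ref{prop:trace} gives (i), and it gives (ii) when $\hat u(P)\le\frac12$.
  If $\hat u(t_0,x_0)>\frac12$, then Lemma~\ref{lem:past} provides $t_1<t_0$ with $\hat u(t_1,x_0)=\frac12$.
  Hence $N(t_0,x_0)\ge N(t_1,x_0)\gtrsim1$, and (ii) holds again.
  For (iii), by (ii) and \eqref{eq:Ngrowth} there is $\tau>0$, depending only on $A$, $f$, and $d$, such that $\hat u(t_0-\tau,x_0)\le\frac12$.
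  We now apply \eqref{eq:Harnack} to $\bar v-v$.
\end{proof}

\section{Construction of entire solutions}
\label{sec:construction}

In this section we show that every measure occurs as a trace.

\begin{proposition}
  \label{prop:onto}
  The map $\tr\colon\m E\to\m M$ is continuous and surjective.
  If $(\tr u_n)$ has bounded mass, then $(u_n)$ has a subsequence that converges in $\m E$.
\end{proposition}

\begin{proof}
  Fix a base point $P$.
  If $u_n\to u$ in $\m E$, then $\hat u_n(P)\le1-\eta$ for some $\eta>0$ and all $n$.
  For fixed $s$, the measures $\nu_s^P$ associated with $u_n$ converge to those of $u$ by dominated convergence.
  The rate in \eqref{eq:rate} is uniform in $n$, so the measures $\nu^P$ converge as well.
  By \eqref{eq:shift}, $\tr u_n\to\tr u$.

  If the traces of a sequence $(u_n)$ have bounded mass, then \eqref{eq:N} and Lemma~\ref{lem:front}(iii) give $\sup_n\hat u_n(P)<1$.
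  By parabolic estimates, a subsequence converges to an entire solution, and this solution is not $\bar u$.

  It follows that the image of $\tr$ is closed.
  So it suffices to realize a dense set of measures.
  Let $\nu$ be supported in $\{b\ge2b_0\}$ for some $b_0>0$, and view it as a measure on $\m B$, rotation invariant as above.
  Define
  \begin{equation*}
    U(t,x)\coloneqq\int\e^{(1+|\xi|^2/2)t-\xi\cdot x}\,b(\xi)^{-1}\nu(\mathrm d\xi).
  \end{equation*}
  Its Appell transform is $M_s\coloneqq G_{1/s}*(\nu/b)$.
  Thus $M_s$ has constant mass, and $b_+M_s\dd\xi\to\nu$.
  Let $u_n$ solve \eqref{eq:KPP} for $t>-n$ with $u_n(-n,\cdot)=\min\{\rho U(-n,\cdot),\bar u\}$.
  Let $m_s^n$ be the Appell transform of $u_n/\rho$, and let $V_n$ be its potential.
  Since $f(z)\le z$, we have $u_n\le\rho U$, and so $m^n_s\le M_s$.

  In the rest of the proof, constants may depend on $\nu$.
  The mass of $M_s$ on $\{b<b_0\}$ is $O(\e^{-\kappa s})$ for some $\kappa>0$.
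  On $\{b\ge b_0\}$ we have $U(-s,-s\xi)\lesssim\e^{-b_0s}$ and $\rho(-s\xi)\lesssim s$ for $s\ge1$.
  So on this set $V_n\lesssim s^{-p}$ by \eqref{eq:F2}, and $m^n_n=M_n$ when $n$ is large.
  By the first identity in \eqref{eq:Jprime}, for $1\le s\le n$,
  \begin{equation*}
    \int(M_s-m^n_s)=\int(M_n-m^n_n)+\int_s^n\!\!\int V_n\,m^n_\sigma\dd\xi\dd\sigma\lesssim s^{1-p}.
  \end{equation*}
  A subsequence of $(u_n)$ converges to an entire solution $u\le\rho U$.
  This bound shows that $u\ne\bar u$.
  The Appell transform of $u/\rho$ is within $O(s^{1-p})$ of $M_s$ in $L^1$, so $\tr u=\nu$.
\end{proof}

\section{Tail asymptotics}
\label{sec:tail}

The trace is a weak limit, but it determines the pointwise values of $u$ ahead of the front up to a small relative error.
Given a base point $P$ and $L>0$, let
\begin{equation*}
  Q(P,L)\coloneqq\int_{\m B}\frac{2\sinh(Lb)}b\dd\nu^P\ge2L\,N(P).
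\end{equation*}

\begin{proposition}
  \label{prop:tail}
  There is a constant $L_0$ such that if $u\in\m E$, $\hat u(P)\le1-\eta$, and $L\ge L_0$, then
  \begin{equation*}
    \big|\e^{2L}v^P(-L,0)-Q(P,L)\big|\lesssim_\eta L^{-\delta}\big[Q(P,L)+L\big].
  \end{equation*}
\end{proposition}

The proof is a method of images in time.
We evolve $v^P(-s,\cdot)$ under the linearized equation up to the two times $-L$ and $L$.
With suitable weights, the two kernels nearly cancel in the layer, where the absorption is strong.

\begin{proof}
  Implicit constants may depend on $\eta$ but not on $L$.
  For $s>L$, let
  \begin{equation*}
    H_\pm(s)\coloneqq\e^{\mp2L}\,\e^{s\pm L}\big(G_{s\pm L}*v^P(-s,\cdot)\big)(0).
  \end{equation*}
  A change of variables and \eqref{eq:v} give
  \begin{equation*}
    H_\pm(s)=\int R_\pm m_s,\qquad H_\pm'(s)=\int R_\pm Vm_s,\qquad R_\pm\coloneqq\Big(\frac s{s\pm L}\Big)^{D/2}\exp\Big(-\frac{L(L\pm sb)}{s\pm L}\Big).
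  \end{equation*}
  Set $H\coloneqq H_--H_+$ and $\Gamma\coloneqq R_--R_+$.
  We write $\sigma\coloneqq s\pm L\in(0,2s]$.

  \emph{The outer zone.}
  For $b<0$, \eqref{eq:outer} gives
  \begin{equation*}
    R_\pm m_s\lesssim s^{D+1}\br\xi\,\sigma^{-D/2}\,\e^{(s^2b-L^2)/\sigma}\lesssim s^{D+1}\br\xi\,\e^{sb/2}.
  \end{equation*}
  So the outer zone contributes $O(s^{-2})$ to $H_\pm$ and to $H_\pm'$.

  \emph{The layer.}
  If $s\le L^2$ and $L_0$ is large, then $s|b|\le L^{1-2\delta}\le L/2$ in the layer.
  Hence
  \begin{equation}
    \label{eq:Rsmall}
    R_\pm\le(L^2/\sigma)^{D/2}\e^{-L^2/(2\sigma)}\lesssim\e^{-L^2/(8s)}\qquad\text{for }L<s\le L^2\text{ and }|b|\le\ell_s .
  \end{equation}
  If $s\ge L^2$, then $L\ell_s\le1$, so $R_\pm\lesssim1$ in the layer for all $s>L$.
  Also,
  \begin{equation*}
    \log\frac{R_-}{R_+}=\frac D2\log\frac{s+L}{s-L}-\frac{2L^3}{s^2-L^2}+\frac{2Ls^2b}{s^2-L^2}.
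  \end{equation*}
  Let $S\coloneqq L^{2-\delta}\ge2L$ and let $\gamma(s)$ be the maximum of $|\Gamma|$ over the layer.
  We have shown that
  \begin{equation*}
    \gamma(s)\lesssim\e^{-L^\delta/8}\ \text{ for }s\le S,\qquad\gamma(s)\lesssim\frac Ls+\frac{L^3}{s^2}+L\ell_s\ \text{ for }s\ge S .
  \end{equation*}
  Recall that $J$ is nondecreasing and $J\lesssim\sqrt s$.
  Summing over dyadic scales and using $\delta\le\frac14$, we obtain
  \begin{equation}
    \label{eq:gamma}
    \int_L^\infty\gamma\,\Big(J'+\frac Js\Big)\dd s\lesssim1+LS^{-1/2}+L^3S^{-3/2}+LS^{-\delta}\lesssim L^{1-\delta}.
  \end{equation}

  \emph{The inner zone.}
  The function $\Gamma$ is increasing in $b$, so $\Gamma\ge-\gamma(s)$ in the inner zone.
  Therefore
  \begin{equation*}
    \int_{\{b>\ell_s\}}|\Gamma|\,m_s\le H(s)+3\gamma(s)J(s)+O(s^{-2}).
  \end{equation*}
  Using \eqref{eq:inner} and \eqref{eq:Jprime}, we combine the three zones to get
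  \begin{equation}
    \label{eq:Hprime}
    |H'|\lesssim s^{-1-\delta}|H|+\gamma\,\Big(J'+\frac Js\Big)+s^{-2}.
  \end{equation}

  \emph{The endpoints.}
  For fixed $L$, we have $\Gamma=2\sinh(Lb)+O_L(s^{-1})$ on $\{|b|\le1\}$ as $s\to\infty$.
  Since $\ell_sJ(s)\to0$ and $J(s)/s\to0$, Proposition~\ref{prop:trace} shows that $H(s)\to Q(P,L)$.
  As $s\searrow L$, we have $H_-(s)\to\e^{2L}v^P(-L,0)$.
  The function $R_+$ is decreasing in $b$, so \eqref{eq:Rsmall} and the outer estimate give $H_+(L)\lesssim\e^{-L/8}J(L)+1\lesssim1$.

  We now integrate \eqref{eq:Hprime} from $s=\infty$.
  Gr\"onwall's inequality and \eqref{eq:gamma} give $|H|\lesssim Q(P,L)+L^{1-\delta}$ on $(L,\infty)$.
  Inserting this in \eqref{eq:Hprime}, we find $|H(s)-Q(P,L)|\lesssim L^{-\delta}Q(P,L)+L^{1-\delta}$ for all $s>L$.
  We conclude by letting $s\searrow L$.
\end{proof}

\section{Uniqueness and classification}
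\label{sec:uniqueness}

It remains to show that the trace determines the solution.
We prove a stronger statement.

\begin{proposition}
  \label{prop:compare}
  If $u_1,u_2\in\m E$ and $\tr u_1\le\tr u_2$, then $u_1\le u_2$.
\end{proposition}

We slide $u_2$ in time and argue separately ahead of the front, at the front, and behind it.
In the following three lemmas, $u_1$ and $u_2$ are arbitrary elements of $\m E$, and subscripts indicate the solution to which a quantity belongs.
No constant depends on $u_1$ or $u_2$.

\subsection{Three regions}

\begin{lemma}
  \label{lem:ahead}
  For each $\tau>0$ there is $\eps(\tau)>0$ with the following property.
  If $\tr u_1\le\e^{-\tau}\tr u_2$, then $u_1\le u_2$ on $\{N_2\le\eps(\tau)\}$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:front}(ii), we may assume that $\tr u_2\ne0$.
  Suppose $N_2(t,x)\le\eps<1$.
  Choose $P=(t+L,x)$ with $N_2(P)=1$.
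  By \eqref{eq:Ngrowth}, $L\ge\frac12\log(1/\eps)$.
  Since $N_1(P)\le1$, Lemma~\ref{lem:front}(iii) allows us to apply Proposition~\ref{prop:tail} to both solutions with the same universal $\eta$.
  We have $Q_1\le\e^{-\tau}Q_2$ and $Q_2\ge2L$, so
  \begin{equation*}
    \e^{2L}\big[\hat u_2(t,x)-\hat u_1(t,x)\big]\ge\big(1-\e^{-\tau}-CL^{-\delta}\big)\,Q_2(P,L).
  \end{equation*}
  This is positive once $\eps$ is small.
\end{proof}

\begin{lemma}
  \label{lem:gap}
  For all $\tau,\eps,A>0$ there is $\kappa>0$ with the following property.
  If $u_1\le u_2$ and $\tr u_1\le\e^{-\tau}\tr u_2$, then $\hat u_2-\hat u_1\ge\kappa$ on $\{\eps\le N_2\le A\}$.
\end{lemma}

\begin{proof}
  Let $P$ lie in this set.
  The function $w\coloneqq v_2^P-v_1^P\ge0$ satisfies $\partial_tw\ge\frac12\Delta w-\Lambda w$.
  Using $0\le b_+\le1$, Lemma~\ref{lem:front}(iii), and \eqref{eq:rate}, we find for $s\ge1$ that
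  \begin{equation*}
    \e^{(\Lambda+1)s}w(0,0)\ge J_2(s)-J_1(s)\ge I_2(s)-I_1(s)\ge(1-\e^{-\tau})\eps-C_As^{-\delta}.
  \end{equation*}
  It suffices to fix $s$ large.
\end{proof}

Behind the front, we use the speed at which the front recedes in the past.
This is why we need no strict stability of $\bar u$.

\begin{lemma}
  \label{lem:behind}
  There is $\eta_0\in(0,\frac12]$ such that if $u_1\le u_2$ on $\{\hat u_2\le1-\eta_0\}$, then $u_1\le u_2$ everywhere.
\end{lemma}

\begin{proof}
  Let $\kappa\coloneqq1/(8d)$.
  Choose $\eta_0$ so that $f'$ varies by at most $\kappa$ on intervals of length $\eta_0$.
  Let $w\coloneqq(u_1-u_2)_+$.
  Where $w>0$, we have $(1-\eta_0)\bar u<u_2<u_1\le\bar u$.
  So $w$ vanishes on $\partial\Omega$ and is a bounded subsolution of
  \begin{equation}
    \label{eq:lin}
    \partial_tw=\tfrac12\Delta w+[f'(\bar u)+\kappa]\,w .
  \end{equation}

  We construct a positive supersolution.
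  If $\Omega=\R^d$, let $h\coloneqq1$.
  If $\Omega=\HH^d$, let $h\coloneqq\varphi'(y)+\eps$ with $\eps>0$ small.
  In both cases we claim that
  \begin{equation*}
    \tfrac12h''+f'(\bar u)h\le\kappa h\qquad\text{and}\qquad h'\le0 .
  \end{equation*}
  On $\R^d$ this follows from $f'(1)\le0$.
  On $\HH^d$ we have $h'=\varphi''<0$, and the left side of the first inequality equals $\eps f'(\varphi)$.
  This is at most $\kappa\eps$ for large $y$, since $f'(1)\le0$.
  On the remaining bounded interval, it is at most $\kappa\varphi'$ if $\eps$ is small.
  This proves the claim.
  Consequently
  \begin{equation*}
    Z(t,x)\coloneqq\e^{3t/(4d)}\,h\prod_{i=1}^d\cosh(x_i/d)
  \end{equation*}
  is a supersolution of \eqref{eq:lin}.
  Indeed, the cross term has the sign of $h'$, and $\frac1{2d}+2\kappa=\frac3{4d}$.

  By Proposition~\ref{prop:cone} and \eqref{eq:crude}, $\hat u_2(-s,x)\le\frac12$ for $|x|\le s$ once $s$ is large.
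  So $w(-s,\cdot)$ is supported in $\{|x|\ge s\}$, where $Z(-s,\cdot)\gtrsim\e^{s/(4d)}$.
  The comparison principle gives $w\lesssim\e^{-s/(4d)}Z$ for $t\ge-s$.
  Letting $s\to\infty$, we obtain $w=0$.
\end{proof}

\subsection{Sliding}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
  For $\tau>0$, let $u^\tau\coloneqq u_2(\cdot+\tau,\cdot)$ and $N^\tau\coloneqq N_2(\cdot+\tau,\cdot)$.
  By Theorem~\ref{thm:entire}(iii), which is already proved, $\tr u_1\le\e^{-\tau}\tr u^\tau$.
  By Lemmas~\ref{lem:front}(i) and~\ref{lem:behind}, there is a constant $A$ such that
  \begin{equation}
    \label{eq:reduce}
    u_1\le u^\tau\ \text{ on }\{N^\tau\le A\}\qquad\Longrightarrow\qquad u_1\le u^\tau\ \text{ everywhere}.
  \end{equation}

  We first show that $u_1\le u^\tau$ for large $\tau\ge1$.
  Lemma~\ref{lem:ahead} gives this on $\{N^\tau\le\eps(1)\}$.
  On $\{\eps(1)\le N^\tau\le A\}$, Lemma~\ref{lem:gap} applied to the pair $(0,u^\tau)$ bounds $\hat u^\tau$ from below by a positive constant independent of $\tau$.
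  On the same set, $\hat u_1\lesssim(A\e^{-\tau})^{1/2}$ by Lemma~\ref{lem:front}(ii).
  So \eqref{eq:reduce} applies when $\tau$ is large.

  Let $\tau_*\coloneqq\inf\{\tau>0:u_1\le u^\tau\}$, so that $u_1\le u^{\tau_*}$.
  Suppose $\tau_*>0$.
  Let $\eps\coloneqq\eps(\tau_*/2)$ and $\tau\in[\tau_*/2,\tau_*]$.
  By Lemma~\ref{lem:ahead}, $u_1\le u^\tau$ on $\{N^\tau\le\eps\}$.
  By \eqref{eq:Ngrowth},
  \begin{equation*}
    \{\eps\le N^\tau\le A\}\subset\{\eps\le N^{\tau_*}\le A\e^{\tau_*}\}.
  \end{equation*}
  On the latter set, Lemma~\ref{lem:gap} gives $\hat u^{\tau_*}-\hat u_1\ge\kappa$ for some $\kappa>0$.
  Now $\hat u_2$ is uniformly continuous in time, uniformly in space.
  This follows from interior H\"older estimates for $v_2^P$ near the origin, which by \eqref{eq:crude} do not depend on $P$.
  Hence for $\tau$ slightly less than $\tau_*$, we have $u_1\le u^\tau$ on all of $\{N^\tau\le A\}$.
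  By \eqref{eq:reduce}, this contradicts the definition of $\tau_*$.
  So $\tau_*=0$ and $u_1\le u_2$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
  We proved the existence of the trace and part (iii) in Section~\ref{sec:trace}.
  One direction of (ii) is clear from \eqref{eq:nus}, and the other is Proposition~\ref{prop:compare}.
  In particular, $\tr$ is injective.
  By Proposition~\ref{prop:onto}, it is a continuous bijection.
  If $\nu_n\to\nu$, the same proposition shows that every subsequence of $(u_{\nu_n})$ has a further subsequence that converges in $\m E$.
  The limit has trace $\nu$, so it is $u_\nu$.
  Both spaces are metrizable, and (i) follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:waves} and~\ref{thm:unique}]
  The solution $u_\nu$ has the form $\Psi(x-cte_1)$ if and only if it is invariant under translation by $(\tau,c\tau e_1)$ for all $\tau\in\R$.
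  By Theorem~\ref{thm:entire}, this means that $\e^{\tau(1+|\xi|^2/2-c\xi_1)}\nu=\nu$ for all $\tau$.
  Equivalently, $\nu$ is supported on $\m P_c$.
  This gives the bijection.

  On $\m P_c$, the coordinate $\xi_1$ is bounded below by a positive constant.
  So parts (ii) and (iii) of Theorem~\ref{thm:entire} show that $\Psi$ is nonincreasing in $x_1$.
  Moreover, $N\to\infty$ as $x_1\to-\infty$ and $N\to0$ as $x_1\to+\infty$.
  Lemma~\ref{lem:front} then gives the two limits, and the strong maximum principle gives $\partial_{x_1}\Psi<0$.

  When $c=c_*$, the trace of a wave is a positive multiple of the unit mass at $\sqrt2e_1$.
  Translation by $ae_1$ multiplies this measure by $\e^{-\sqrt2a}$, so all such waves are translates of one another.
  Translations parallel to $\partial\Omega$ and orthogonal to $e_1$ fix the trace, and hence fix the wave.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
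  By \eqref{eq:N}, $N(T_\nu(x),x)=1$.
  So $|L|\le|\log N(t,x)|$ by \eqref{eq:Ngrowth}, and (i) follows from Lemma~\ref{lem:front}(i) and (ii).
  For (ii), take $P=(T_\nu(x),x)$.
  Since $Q(P,L)\ge2L$, Lemma~\ref{lem:front}(iii) and Proposition~\ref{prop:tail} give
  \begin{equation*}
    \hat u_\nu(t,x)=\big[1+O(L^{-\delta})\big]\e^{-2L}Q(P,L).
  \end{equation*}
  Finally, $2\e^{-2L}\sinh(Lb)=(1-\e^{-2Lb})\,\e^{-(1+|\xi|^2/2)L}$.
  The formula now follows from \eqref{eq:shift}, after a spherical average as in \eqref{eq:N}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
  For $\Phi$, we have $2L=\sqrt2x_1+\log(\varphi(y)/y)$ at $t=0$.
  Theorem~\ref{thm:tail}(ii) then reads
  \begin{equation*}
    \Phi(x_1,y)=\big[1+O(L^{-\delta})\big]\,2L\,y\,\e^{-\sqrt2x_1}.
  \end{equation*}
  Let $y_n\to\infty$.
  A subsequence of $\Phi(x_1+\frac1{\sqrt2}\log y_n,\,y+y_n)$ converges locally uniformly to a solution of the wave equation of speed $c_*$ on $\R^d$.
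  By the display, the limit is asymptotic to $\sqrt2x_1\e^{-\sqrt2x_1}$ as $x_1\to\infty$.
  In particular, it is a traveling wave.
  By Theorem~\ref{thm:waves} on $\R^d$, its trace is a point mass at $\sqrt2e_1$, so it depends only on $x_1$.
  Its tail identifies it as $w_*$.
  The convergence is uniform in $x_1$ because $\Phi(\cdot,y)$ is monotone and takes values in $[0,1]$, while $w_*$ decreases from $1$ to $0$.
\end{proof}

\end{document}
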